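\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A_n}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\vv}{\mathsf v}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Universality for arithmetic Laguerre-type ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Galois conjugates of a typical totally positive algebraic integer of large degree are spaced like the eigenvalues of the Gaussian orthogonal ensemble. This holds for all but an exponentially small fraction of the integers of degree $n$ and trace at most $tn$, for every $t$ above the Schur--Siegel--Smyth constant. Below that constant there are no such integers of large degree. The trace may be replaced by $\operatorname{Tr}V(\alpha)$ for any nonconstant polynomial $V$ with positive leading coefficient. Weighting by a power of the discriminant produces the unitary and symplectic statistics, and more generally those of $\mathrm{Sine}_\beta$ for every $\beta\ge1$ (Theorem \ref{main} and Corollary \ref{cor}).

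The proof needs no knowledge of the limiting density. It shows that the arithmetic restrictions on moving the conjugates reduce to one congruence, modulo a binary form of degree at most a power of $\log n$.
\end{abstract}

\maketitle

\section{Introduction}

The ensembles of this paper are finite sets of integer polynomials. Let $V$ be a real polynomial of degree $m\ge1$ with positive leading coefficient, and let $t\in\mathbb R$. Denote by $\A$ the set of monic irreducible $P\in\mathbb Z[X]$ of degree $n$ whose roots are real and satisfy
\begin{equation}\label{def}
0<x_1<\dots<x_n,\qquad \sum_{i=1}^nV(x_i)\le tn .
\end{equation}
These are the minimal polynomials of the totally positive algebraic integers $\alpha$ of degree $n$ with $\operatorname{Tr}V(\alpha)\le tn$. For $\beta\ge1$ we equip $\A$ with the probability measure
\begin{equation}\label{meas}
\mathbb P_{n,\beta}(P)=\frac{\Delta(P)^{\beta-1}}{Z_{n,\beta}},\qquad
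\Delta(P)=\prod_{i<j}(x_j-x_i)=\sqrt{\operatorname{disc}P}.
\end{equation}
The principal case is the uniform measure, $\beta=1$.

Let $\lambda_V$ be the lower limit of $\operatorname{Tr}V(\alpha)/\deg\alpha$ over totally positive algebraic integers, as $\deg\alpha\to\infty$. If $t<\lambda_V$, then $\A$ is empty for large $n$. We show that for \emph{every} $t>\lambda_V$ the spacings of the roots follow the random matrix law with parameter $\beta$.

For $V(x)=x$ the threshold is the Schur--Siegel--Smyth constant $\lambda_{\rm SSS}$. It was long expected to equal $2$, until Smith \cite{Sm} proved that it is smaller. One has $1.8022\le\lambda_{\rm SSS}\le1.8216$ by \cite{OSS,NG,OS}.

Lebesgue measure on the coefficients of $P$ equals $\Delta(x)\,dx$ in terms of the roots. Hence \eqref{meas} is an arithmetic counterpart of the Laguerre-type matrix ensembles with eigenvalue density proportional to $\Delta(x)^\beta\prod x_i^\gamma e^{-V(x_i)}$. For these, Deift, Gioev, Kriecherbauer and Vanlessen \cite{DGKV} proved universality in the orthogonal and symplectic cases. Bulk universality for continuous log-gases has since been extended to all $\beta$ \cite{BEY,Sh}. The limit, the process $\mathrm{Sine}_\beta$ of \cite{VV}, has been characterized by its free energy \cite{LS,EHL}, its DLR equations \cite{As,CL} and its loop equations \cite{BH}.

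A broader aim of the subject is to establish these laws for systems that contain no random matrix, notably in number theory; see \cite{De}. The results for roots of integer polynomials that we know of let an auxiliary parameter tend to infinity first. In \cite{KS} it is the size of the finite field. In \cite{DH,CH,GKZ} it is essentially the height, and lattice points are then counted by volume. When $t$ is fixed and $n\to\infty$, the closest earlier work concerns the macroscopic scale. Smith \cite{Sm} characterized the possible limiting distributions $\mu$ of conjugates in suitable compact sets by Smyth's inequalities
\begin{equation}\label{smyth}
\int\log|D|\,d\mu\ge0,\qquad 0\ne D\in\mathbb Z[X].
\end{equation}
Orloski and Talebizadeh Sardari \cite{OS} counted, on the exponential scale $n^2$, the algebraic integers with a given approximate distribution.

Approximation by the continuous ensemble fails in this regime. For $V(x)=x$ it would predict the Marchenko--Pastur law with mean $t$, for which $\int\log x\,d\mu=\log t-1$. This violates \eqref{smyth} whenever $t<e$. Integrality therefore changes the global distribution of the roots. Our result is that it leaves the local statistics unchanged.

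We use ratios of consecutive gaps, as in \cite{OH}, since they need no unfolding. Put $h_i=x_{i+1}-x_i$. For bounded continuous $f:\mathbb R^d\to\mathbb R$ let
\begin{equation}\label{Af}
A_f(x)=\frac1n\sum_{i=1}^{n-d-1}f\Bigl(\log\frac{h_{i+1}}{h_i},\dots,\log\frac{h_{i+d}}{h_{i+d-1}}\Bigr).
\end{equation}
Let $a_\beta(f)$ be the expectation of one such summand under the Palm measure of $\mathrm{Sine}_\beta$. For $\beta=1,2,4$ this process is the bulk limit of the Gaussian orthogonal, unitary and symplectic ensemble respectively.

\begin{theorem}\label{main} {\bf (bulk).}
Let $t>\lambda_V$ and $\beta\ge1$. Then $\A$ is nonempty for large $n$. For every $d$, every bounded continuous $f$ on $\mathbb R^d$ and every $\varepsilon>0$ there is $c>0$ such that, for large $n$,
\[
\mathbb P_{n,\beta}\bigl(|A_f(x)-a_\beta(f)|>\varepsilon\bigr)\le e^{-cn}.
\]
\end{theorem}

Dividing each gap by a local mean spacing gives the classical formulation.

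\begin{corollary}\label{cor}
Let $t>\lambda_{\rm SSS}$, for instance $t=2$, and let $G_1$ be the Gaudin--Mehta distribution function of GOE spacings. For every $\varepsilon>0$ and every sufficiently large integer $R$ there is $c>0$ with the following property. For large $n$, all but a fraction $e^{-cn}$ of the totally positive algebraic integers of degree $n$ and trace at most $tn$ have conjugates satisfying
\[
\sup_{s\ge0}\Bigl|\frac1n\#\Bigl\{i\le n-R:\ \frac{x_{i+1}-x_i}{(x_{i+R}-x_i)/R}\le s\Bigr\}-G_1(s)\Bigr|\le\varepsilon .
\]
\end{corollary}

\begin{remark}
Because the bounds are exponential, they persist in every subfamily of relative weight $e^{-o(n)}$. The statements concern averages over all the conjugates of one algebraic integer. We prove nothing about a prescribed location or about the edges, and we give no explicit value for $c$.
\end{remark}

The paper is organized as follows. Section \ref{s2} proves a determinant inequality for integer linear functionals on polynomials. This is the source of the congruence mentioned in the abstract, and Remark \ref{strategy} explains its use. Section \ref{s3} shows that a typical $P\in\A$ has a large discriminant and few nearly coincident roots. The construction there builds on Smith's use of the geometry of numbers and on Robinson's device of adjusting coefficients with Chebyshev polynomials (see \cite{Sm}). Section \ref{s4} proves universality for a continuous log-gas in which some particles are frozen at arbitrary positions. It adapts the free energy and screening ideas of \cite{LS} and the convexity idea of \cite{EHL}. Section \ref{s5} combines these results.

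\smallskip
{\bf Notational remark.} Throughout, $n$ is large and $L=\log n$. The positive constants $c,C$ may depend on $V,t,\beta,f,\varepsilon$, and all error terms are uniform in the polynomials considered. We write $\mathcal P_n$ for the real polynomials of degree $<n$, and $\Lambda_n\subset\mathcal P_n$ for those with integer coefficients. For $z\in\mathbb C^n$ let $P_z=\prod(X-z_i)$ and $\Delta(z)=\prod_{i<j}|z_i-z_j|$. A \emph{configuration} is a tuple $0<x_1<\dots<x_n$, and
\[
\delta_i=\delta_i(x)=\min\Bigl(1,\ x_i,\ \min_{j\ne i}|x_i-x_j|\Bigr).
\]
For $P\in\A$ we have $\sum(x_i+x_i^m)\le Cn$, $\Delta(P)\ge1$ and $\prod x_i\ge1$. In particular $x_1\ge C^{-n}$. The \emph{weight} of a subset of $\A$ is the sum of $\Delta(P)^{\beta-1}$ over it.

\section{Integer functionals}\label{s2}

\subsection{Lattices and roots}
Let $\Lambda$ be a lattice in an $N$-dimensional normed space with unit ball $\mathcal B$, and let $\lambda_j^*$ be the successive minima of the dual lattice in the dual norm. The transference theorems \cite{Ba}, with the theorems of John and Minkowski, give the standard bounds
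\begin{gather}
\text{covering radius of }\Lambda\ \le\ N^2/\lambda_1^*,\label{cov}\\
\#(\Lambda\cap\mathcal B)\le N^{CN}\,\frac{\vol\mathcal B}{\covol\Lambda}\,\prod_j\max(1,1/\lambda_j^*).\label{count}
\end{gather}
Suppose that the norm is Euclidean and the covering radius is $\varrho<T$. Let $\omega_N$ be the volume of the unit ball. Comparison with Voronoi cells shows that the number of points of a translate of $\Lambda$ in a ball of radius $T$ lies between the two numbers
\begin{equation}\label{vor}
\omega_N(T\pm\varrho)^N/\covol\Lambda .
\end{equation}

Put $\tau=n^{-3}$. For a configuration $x$, for $G\in\mathcal P_n$ and for $y\in\mathbb R^n$, define
\[
\|G\|_x^2=\sum_i\Bigl(\frac{G(x_i)}{\delta_iP_x'(x_i)}\Bigr)^2,\qquad
|y-x|_x^2=\sum_i\Bigl(\frac{y_i-x_i}{\delta_i}\Bigr)^2 .
\]
In the norm $\|\cdot\|_x$ the lattice $\Lambda_n$ has covolume $1/(\Delta(x)\prod\delta_i)$. The ellipsoid $\{y:|y-x|_x\le\tau\}$ has volume $\vv(x)=\omega_n\tau^n\prod\delta_i$.

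\begin{lemma}\label{pert}
{\rm(a)} If $|y-x|_x\le2\tau$, then $\Delta(y)/\Delta(x)=1+O(n^{-1})$, and each of the ratios $\delta_i(y)/\delta_i(x)$, $\|G\|_y/\|G\|_x$ and $\|P_y-P_x\|_x/|y-x|_x$ is $1+O(n^{-2})$.

{\rm(b)} If $\|G\|_x\le\tau$, then $P_x+G=P_y$ for a configuration $y$ with $|y-x|_x\le\tau(1+O(n^{-2}))$.
\end{lemma}

\begin{proof}
Write $G=P_x\sum v_j/(X-x_j)$, where $v_j=G(x_j)/P_x'(x_j)$. In (a), every difference of two points changes by a factor $1+O(\tau)$. Moreover
\begin{gather*}
\frac{G(y_i)}{P_y'(y_i)}=(1+O(n\tau))\Bigl(v_i+(y_i-x_i)\sum_{j\ne i}\frac{v_j}{y_i-x_j}\Bigr),\\
\frac{P_y(x_i)}{P_x'(x_i)}=(1+O(n\tau))(x_i-y_i),
\end{gather*}
and the sum over $j\neq i$ is at most $2\sqrt n\,\|G\|_x$ in modulus. This proves (a). In (b), if $v_i\ne0$ then $1+\sum v_j/(X-x_j)$ is positive at both points $x_i\pm2|v_i|$. So $P_x+G$ has a root within $2|v_i|$ of $x_i$, and (a) applies.
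\end{proof}

\subsection{Annihilators}
An \emph{integer functional} is a linear map $\ell:\mathcal P_n\to\mathbb R$ with $\ell(\Lambda_n)\subset\mathbb Z$. A \emph{form of degree $r$} is a polynomial $D$ with $\deg D\le r$, regarded as a binary form. It has a zero of order $r-\deg D$ at infinity, and divisibility is understood accordingly.

A nonzero form $D$ of degree $r$ \emph{annihilates} $\ell$ if $\ell(D\mathcal P_{n-r})=0$. The least such $r$ is the \emph{rank} of $\ell$; this is Sylvester's apolarity. Counting equations shows that $1\le r\le\lceil n/2\rceil$ for $\ell\ne0$. By linear algebra, the rank of an integer functional is the same over $\mathbb Q$ and over $\mathbb C$. We choose an annihilator $D_\ell$ of least degree with coprime integer coefficients.

\begin{lemma}\label{alg}
Let $\ell\neq0$ be an integer functional of rank $r$, and let $D=D_\ell$.

{\rm(a)} Every annihilator of degree at most $n-r$ is a multiple of $D$.

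{\rm(b)} There is an integer $N\ne0$ such that, for all forms $R$ of degree $n-2r+1$,
\[
\det\bigl(\ell(X^{a+b}R)\bigr)_{0\le a,b<r}=N\operatorname{Res}(D,R).
\]

{\rm(c)} If $\ell$ and $\ell'$ have ranks at most $n/4$, then $D_{\ell+j\ell'}=\pm\operatorname{lcm}(D_\ell,D_{\ell'})$ for some integer $0\le j\le n$.
\end{lemma}

\begin{proof}
After a projective change of variable over $\mathbb C$, we may suppose that $D$ has no zero at infinity. Then $\ell$ descends to the algebra $\mathbb C[X]/(D)$. The kernel of the pairing $\ell(AB)$ on this algebra is an ideal. Its generator divides $D$ and annihilates $\ell$. By minimality, the pairing is nondegenerate.

Polynomials of degree $<r$ span the algebra, so (a) follows. The determinant in (b) is the determinant of the pairing times that of multiplication by $R$. It is therefore a nonzero constant multiple of $\operatorname{Res}(D,R)$.

Now return to the original variable. The determinant and the resultant are both integer polynomials in the coefficients of $R$. The resultant is primitive, because $D$ is nonzero modulo every prime. Hence $N\in\mathbb Z$.

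In (c), the least common multiple $M$ annihilates $\ell+j\ell'$. Let $M_\theta$ be obtained by removing one zero $\theta$ from $M$. By (a), $M_\theta$ does not annihilate both $\ell$ and $\ell'$, so it annihilates $\ell+j\ell'$ for at most one $j$. Avoid these values of $j$ and apply (a) again.
\end{proof}

The next inequality says that a functional of high rank must be large.

\begin{proposition}\label{key}
Let $\ell,r,D$ be as above. Let $z_1,\dots,z_n$ be distinct complex numbers of modulus at most $n^2$, and put $d_i=\min(1,\min_{j\ne i}|z_i-z_j|)$. Suppose that $\xi_i=\ell(P_z/(X-z_i))$ satisfies $|\xi_i|\le\Xi/\rho_i$, where $0<\rho_i\le1$. Then
\[
\frac{n-2r+1}{rn}\sum_i\log|D(z_i)|+(r-1)\frac{\log\Delta(z)}{\binom n2}
\le\log\Xi+CL+\frac1n\sum_i\log\frac1{\rho_i^2d_i}.
\]
\end{proposition}

\begin{proof}
Take two $r$-element sets of indices $J,J'$ with exactly one common element $o$. Apply Lemma \ref{alg}(b) to $R=\prod_{i\notin J\cup J'}(X-z_i)$. Replace the monomials by the basis $\prod_{i\in J\setminus\{j\}}(X-z_i)$, $j\in J$, in the rows, and by the analogous basis for $J'$ in the columns. The determinants of these changes of basis have moduli $\Delta(z_J)$ and $\Delta(z_{J'})$. The new matrix has entry $\xi_o$ in position $(o,o)$. Its other entries are
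\[
\ell\Bigl(\frac{(X-z_o)P_z}{(X-z_j)(X-z_l)}\Bigr)=\frac{(z_j-z_o)\xi_j-(z_l-z_o)\xi_l}{z_j-z_l}.
\]
Each entry is at most $4n^2\Xi/(\rho_j\rho_ld_j)$ in modulus. Since $|N|\ge1$,
\[
\Delta(z_J)\Delta(z_{J'})\prod_{i\notin J\cup J'}|D(z_i)|\le r!\,(4n^2\Xi)^r\prod_{j\in J}\frac1{\rho_jd_j}\prod_{l\in J'}\frac1{\rho_l}.
\]
Take logarithms, average over all pairs $(J,J')$, and divide by $r$.
\end{proof}

If $z$ consists of the roots of some $P\in\A$, the first sum in the proposition equals $\log|\operatorname{Res}(D,P)|$. This is nonnegative, because $P$ is irreducible and $\deg D<n$.

\begin{corollary}\label{common}
Suppose that, for some norm, every nonzero integer functional satisfies
\begin{equation}\label{rank}
\log\|\ell\|\ge c\operatorname{rank}\ell-CL^2 .
\end{equation}
Let $L^2\le H\le\sqrt n$. Then the integer functionals of norm at most $e^H$ span a space of dimension $O(H)$. If this space is nonzero, they have a common annihilator $M=D_\ell$ of degree $O(H)$, where $\|\ell\|\le n^2e^H$.
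\end{corollary}

\begin{proof}
Start with one of them, $\ell$. As long as another one, $\ell'$, is not annihilated by $D_\ell$, replace $\ell$ by $\ell+j\ell'$ as in Lemma \ref{alg}(c). The rank increases at each step. During the first $n$ steps the norm stays below $n^2e^H$, so the rank stays $O(H)$ by \eqref{rank}. Thus the process stops after $O(H)$ steps. The functionals annihilated by a form of degree $k$ make up a space of dimension $k$.
\end{proof}

\begin{remark}\label{strategy}
By \eqref{cov}, only the short integer functionals prevent a real polynomial from being rounded to an integer one with nearly the same roots. By Corollary \ref{common}, their values depend only on a residue class modulo $M$. Fixing that class means fixing a few sums of rational functions of the roots. We shall resample almost all the roots of $P$ according to a continuous log-gas, restore these few sums by moving a few other roots, and then round. The low rank of the obstruction plays a part similar to that of the finite rank of Widom's correction term in \cite{DGKV}.
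\end{remark}

\section{A priori estimates}\label{s3}

Put $b=n^{-1/4}$. For suitable fixed $c,C$, call $P\in\A$ \emph{regular} if
\begin{equation}\label{reg}
\log\Delta(P)\ge cn^2,\qquad \sum_i\log\frac1{\delta_i}\le CnL^2,
\end{equation}
and no interval of length $b$ contains more than $n^{19/20}$ roots of $P$. The aim of this section is the following result.

\begin{theorem}\label{apriori}
If $t>\lambda_V$, then $\A\ne\emptyset$ for large $n$, and $P$ is regular with probability at least $1-e^{-cnL^2}$.
\end{theorem}

We use the notation
\begin{gather*}
F=\beta^{-1}\log Z_{n,\beta},\qquad \Delta_\eta(P)=\prod_{i<j}\max(|x_i-x_j|,\eta),\\
U_\mu(z)=\int\log|z-u|\,d\mu(u),\qquad I(\mu)=\int U_\mu\,d\mu .
\end{gather*}
Recall that $I$ is concave on compactly supported probability measures.

\subsection{Lower bounds}

\begin{lemma}\label{constr}
Fix $C_0\ge1$. Let $\mu$ be a probability measure on $[0,C_0n]$ with $\mu(J)\le C_0n|J|^{1/2}$ for all intervals $J$. Suppose that $\int V\,d\mu\le t$, that $I(\mu)\ge0$, and that \eqref{smyth} holds whenever $\deg D<n$. Then there are at least $\exp(\frac12n^2I(\mu)-CnL)$ monic irreducible integer polynomials of degree $n$ with positive roots such that
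\[
\log\Delta\ge\tfrac12n^2I(\mu)-CnL,\qquad \sum V(x_i)\le n\int V\,d\mu+CL .
\]
\end{lemma}

\begin{proof}
Write $U=U_\mu$ and $I=I(\mu)$, and note that $I\le C$. Let $l=\lceil AL\rceil$ and $N=n-l+1$, with $A$ to be chosen. The exponents in the factors $n^{\pm C}$ below do not depend on $A$.

\emph{Quantiles.} Let $q$ be the quantile function of $\mu$, and let $z_i=q((i-\theta)/N)$ for $1\le i\le N$, where $0\le\theta<1$. These points are $cn^{-4}$-separated. For $u\in[0,C_0n]$, the function $\log\max(|u-\cdot|,n^{-10})$ has variation $O(L)$ on this interval, and its $\mu$-integral is $U(u)+O(1/n)$. Hence
\begin{equation}\label{koksma}
\sum_i\log\max(|u-z_i|,n^{-10})=NU(u)+O(L).
\end{equation}
It follows that
\[
|P_z(u)/(u-z_i)|\le n^Ce^{NU(u)},\qquad \log|P_z'(z_i)|=NU(z_i)+O(L).
\]
Integrating \eqref{koksma} against $\mu$ gives $\sum U(z_i)=NI+O(L)$. Therefore $\log\Delta(z)=\frac12N^2I+O(nL)$.

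\emph{The lattice.} Give $\mathcal P_N$ the norm $\sup_{[0,C_0n]}|G|e^{-NU}$. Apply Proposition \ref{key} in dimension $N$, with $\rho_i=1$ and $\Xi=n^C\|\ell\|$, and average over $\theta$. The sum $\sum\log|D(z_i)|$ has mean $N\int\log|D|\,d\mu\ge0$. We obtain $\|\ell\|\ge n^{-C}$ for every nonzero integer functional. By \eqref{cov}, $\Lambda_N$ has covering radius at most $n^C$.

The box $\{G:|G(z_i)|\le e^{NU(z_i)}\text{ for all }i\}$ lies in a ball of radius $n^C$, by Lagrange interpolation. Its volume in the space of coefficients is at least $\exp(\frac12N^2I-CnL)$. Some translate of it contains at least $4^{-N}$ times that many points of $4\Lambda_N$. Hence every ball of a suitable radius $n^C$ contains at least $\exp(\frac12N^2I-CnL)$ points of $2+4\Lambda_N$.

\emph{The leading coefficients.} Let $y_i=q(i/N)$ for $1\le i<N$, and $Y=\prod(X-y_i)$. Define a monic polynomial $T$ of degree $l$ by
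\[
T(20+20\cos\phi)=2\cdot10^l\Bigl(\cos l\phi+\sum_{j=1}^{l-1}c_j10^{-j}\cos(l-j)\phi+c_0\Bigr).
\]
Choose $c_1,\dots,c_{l-1}\in[-1,1]$ successively so that the coefficients of $X^{n-1},\dots,X^N$ in $YT$ are even integers. Then choose $|c_0|\le\frac14$ so that $|T(y_i)|\ge10^l/(4n)$ for all $i$. This is possible because each $i$ excludes an interval of length $1/(4n)$.

The sum over $j$ is bounded by $1/9$, and its derivative in $\phi$ by $l/9$. So $T$ has $l$ zeros in $(0,40)$, and $|T'|\ge c10^l$ at each of them. Also $|T|\ge10^l$ where $\cos l\phi=\pm1$, and $|T'|\le l^210^l$ on $[0,40]$ by Markov's inequality. It follows that the zeros $w_i$ of $YT$ are separated from each other and from $0$ by $n^{-C}$. By \eqref{koksma},
\[
|(YT)'(w_i)|\ge n^{-C}10^le^{NU(w_i)} .
\]

\emph{Rounding.} Replace the part of $YT$ of degree $<N$ by any of the nearby points of $2+4\Lambda_N$ found above. The result $P$ is irreducible by Eisenstein's criterion. If $A$ is large, then $\|P-YT\|_w\le n^C10^{-l}\le\tau$, so Lemma \ref{pert} applies. The bound on $\Delta(P)$ follows from $\Delta(w)\ge n^{-Cl^2}\Delta(y)$. Finally, on $[0,\infty)$ the function $V$ is the sum of a nonnegative increasing function and a function of bounded variation. Hence $\sum V(y_i)\le N\int V\,d\mu+C$. The zeros of $T$ contribute $O(l)$.
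\end{proof}

\begin{proposition}\label{lower}
We have $F\ge cn^2$. For every $P\in\A$ and $n^{-2}\le\eta\le2b$,
\[
\log\Delta_\eta(P)\le F+C(n^2\sqrt\eta+nL).
\]
\end{proposition}

\begin{proof}
We first smooth a set of conjugates. Let $x_1,\dots,x_N$ be the conjugates of a totally positive algebraic integer of degree $N\ge n$ with $\sum V(x_j)\le tN$. Then $\sum(x_j+x_j^m)\le C_1N$. Put $\sigma=\sqrt\eta$ and $\epsilon=\sigma+L/n$.

Let $\tilde\nu$ be the law of $u=(\sqrt{x_J}+\sigma\chi)^2$, where $J$ is uniform and $\chi$ is an independent standard Cauchy variable. For $\operatorname{Im}w\ge0$ we have $\E\log|w+\sigma\chi|=\log|w+i\sigma|\ge\log|w|$. Factoring differences of squares gives
\begin{gather*}
U_{\tilde\nu}(z)\ge\frac1N\sum_j\log|z-x_j|\quad(z\in\mathbb C),\\
I(\tilde\nu)\ge\frac1{N^2}\sum_{i,j}\log\max(|x_i-x_j|,\eta).
\end{gather*}

Let $\varpi$ be the arcsine law on $[0,8]$. Then $U_\varpi\ge\log2$, and $\log|z-u|\le U_\varpi(z)+\log(C(1+u))$ for $u\ge0$. On the event $\mathcal E=\{|\sigma\chi|>1\text{ or }x_J>C_1n\}$, replace $u$ by an independent sample from $\varpi$. Call the resulting law $\nu$. It has the support and H\"older properties required in Lemma \ref{constr}.

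Since $\E[\log(C(1+u));\mathcal E]\le C\epsilon$, we have $U_\nu\ge U_{\tilde\nu}-C\epsilon$ everywhere. Consequently
\begin{equation}\label{nu}
\begin{gathered}
I(\nu)\ge I(\tilde\nu)-C\epsilon,\qquad
\int\log|D|\,d\nu\ge-C\epsilon\deg D\quad(0\ne D\in\Lambda_n),\\
\int V\,d\nu\le\frac1N\sum V(x_j)+C\epsilon .
\end{gathered}
\end{equation}
The second inequality uses $\prod|D(x_j)|\ge1$. For the third, expand $V(u)$ in powers of $\sigma\chi$ outside $\mathcal E$. Odd powers have mean zero, and positive even powers have mean at most $\sigma$.

Since $t>\lambda_V$, there is a fixed $t_0<t$ such that totally positive integers with $\operatorname{Tr}V(\alpha)\le t_0\deg\alpha$ exist in arbitrarily large degree. Smooth one of them with $\eta=n^{-2}$, and mix the result with a small fixed proportion of $\varpi$. We obtain a measure $\mu_0$ with
\[
\int V\,d\mu_0\le t-c,\qquad I(\mu_0)\ge c,\qquad \int\log|D|\,d\mu_0\ge c\deg D\quad(0\ne D\in\Lambda_n).
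\]
Lemma \ref{constr} now gives $\A\neq\emptyset$ and $F\ge cn^2$.

Next let $\nu$ come from $P\in\A$, and put $\mu=(1-A\epsilon)\nu+A\epsilon\mu_0$ with $A$ a large constant. By \eqref{nu}, $\mu$ satisfies \eqref{smyth} for $\deg D<n$, and $\int V\,d\mu\le t-cA\epsilon/2$. By concavity,
\[
\tfrac12n^2I(\mu)\ge\log\Delta_\eta(P)-Cn^2\epsilon .
\]
If $I(\mu)<0$, the claim follows at once. Otherwise Lemma \ref{constr} produces elements of $\A$ and gives $F\ge\frac12n^2I(\mu)-CnL$.
\end{proof}

\subsection{Upper bounds}
For $P\in\A$ and $0<\rho\le1$, put $\rho_i=\max(\delta_i,\rho)$ and $s_\rho=\frac1n\sum\log(1/\rho_i)$.

\begin{lemma}\label{upper}
Let $\mathcal S\subset\A$. Suppose that for each $P\in\mathcal S$ there is $\rho$ such that $\log\Delta_\rho(P)\le Y$ and one of the following holds:
\begin{itemize}
\item[(i)] $\rho\ge n^{-3}$;
\item[(ii)] $s_\rho\le CL^2$ and $\log\Delta_{\rho/n^2}(P)\ge cn^2$.
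\end{itemize}
Then $\mathcal S$ has weight at most $\exp(\beta Y+O(nL))$.
\end{lemma}

\begin{proof}
Fix $P\in\mathcal S$, with roots $x$, and let $\Omega$ be the polydisc $|z_i-x_i|\le\rho_i/n^2$. We claim that
\begin{equation}\label{cell}
\#\{P_z\in\A:z\in\Omega\}\le e^{CnL}\Delta_\rho(P)\prod\rho_i .
\end{equation}

Let $\mathcal B\subset\mathcal P_n$ be the convex hull of the coefficientwise real parts of $e^{i\phi}(P_z-P)$, for $z\in\Omega$ and $\phi\in\mathbb R$. The dual norm is $\|\ell\|=\sup_\Omega|\ell(P_z-P)|$. For $G\in\mathcal B$ and $y\in\mathbb C$ we have $|G(y)|\le2\prod_j(|y-x_j|+\rho_j/n^2)$. The volume of $\mathcal B$ is at most $2^n$ times the largest determinant of $n$ of its elements. Hence, for any distinct $y_1,\dots,y_n\in\mathbb C$,
\[
\vol\mathcal B\le\frac{4^nn!}{\Delta(y)}\prod_{i,j}\bigl(|y_i-x_j|+\rho_j/n^2\bigr).
\]

Take the $y_i$ independent and uniform on the circles $|y_i-x_i|=\rho_i$. For $i\ne j$,
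\[
\E\log|y_i-y_j|\ge\E\log|y_i-x_j|=\log\max(|x_i-x_j|,\rho).
\]
The inequality $\log(1+a)\le\sqrt a$ gives $\E\log(1+\rho_j/(n^2|y_i-x_j|))\le C/n$ for all $i,j$. Thus $\vol\mathcal B\le e^{CnL}\Delta_\rho\prod\rho_i$.

The function $\ell(P_z)$ is affine in each $z_i$. So on $\Omega$ we have $|\ell(P_z/(X-z_i))|\le n^2\|\ell\|/\rho_i$. Apply Proposition \ref{key} with the $z_i$ independent and uniform on the circles $|z_i-x_i|=\rho_i/n^2$, and take expectations. Subharmonicity gives $\E\sum\log|D(z_i)|\ge0$ and $\E\log\Delta(z)\ge\log\Delta_{\rho/n^2}\ge0$. A union bound gives $\E\log(1/d_i)\le\log(1/\rho_i)+CL$. Therefore
\[
\log\|\ell\|\ge(\operatorname{rank}\ell-1)\frac{\log\Delta_{\rho/n^2}}{\binom n2}-CL-3s_\rho .
\]
In case (i), all dual minima are at least $n^{-C}$. In case (ii), they are at least $e^{-CL^2}$, and by Corollary \ref{common} only $O(L^2)$ of them are less than $1$. In both cases \eqref{count} proves \eqref{cell}.

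Classify the elements of $\mathcal S$ by the dyadic sizes of the $\rho_i$, and by dyadic intervals of length between $\rho_i/(2n^2)$ and $\rho_i/n^2$ containing the $x_i$. There are $e^{O(nL)}$ choices of sizes. For given sizes there are at most $e^{CnL}\prod\rho_i^{-1}$ choices of intervals. Apply \eqref{cell} to one member of each class. This gives $\#\mathcal S\le e^{Y+CnL}$, and each member has weight at most $e^{(\beta-1)Y}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Let $\eta=n^{-2}$. We apply Lemma \ref{upper} and Proposition \ref{lower} to three sets, recalling that $Z_{n,\beta}=e^{\beta F}$.

First, suppose that an interval of length $b$ contains more than $n^{19/20}$ roots. Then
\[
\log\Delta_b\le\log\Delta_{2b}-cn^{19/10}\le F+Cn^{15/8}-cn^{19/10},
\]
and case (i) applies with $\rho=b$.

Second, suppose that $\log\Delta_\eta\le F/2$. Case (i) applies with $\rho=\eta$.

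Third, suppose that $\log\Delta_\eta>F/2$ and $\log\Delta<\log\Delta_\eta-nL^2$. Choose $\rho<\eta$ with $\log\Delta_\rho=\log\Delta_\eta-nL^2$. Then $\log\Delta_\rho\le F-nL^2/2$. Considering pairs of nearest neighbors, and using $x_1\ge C^{-n}$, we find
\begin{equation}\label{srho}
ns_\rho\le2\log(\Delta_\eta/\Delta_\rho)+CnL .
\end{equation}
If $\rho<n^{-3}$, each pair at distance less than $\rho$ contributes at least $L$ to $\log(\Delta_\eta/\Delta_\rho)$ and at most $2L$ to $\log(\Delta_\rho/\Delta_{\rho/n^2})$. Hence $\log\Delta_{\rho/n^2}\ge F/2-3nL^2$. So (i) or (ii) applies.

The three sets have total probability at most $e^{-cnL^2}$. Outside them $P$ is regular, by \eqref{srho} with $\rho\to0$.
\end{proof}

\section{Log-gases with frozen particles}\label{s4}

Let $\Phi\subset\{1,\dots,n\}$ contain $1$ and $n$, with $|\Phi|=o(n/L)$. Indices in $\Phi$ are \emph{frozen}, and the others are \emph{free}. A \emph{run} is a maximal interval of free indices, and we assume that each run has at least two elements. A \emph{fibre} is a nonempty set of increasing tuples $y\in\mathbb R^n$ obtained by prescribing the frozen coordinates and the sum of the coordinates in each run. From now on, $f$ is bounded and Lipschitz.

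\begin{theorem}\label{gas}
For each $\varepsilon>0$ there is $c>0$ such that, for large $n$ and every fibre, the probability measure on the fibre proportional to $\Delta(y)^\beta$ gives mass at most $e^{-cn}$ to $\{|A_f-a_\beta(f)|>\varepsilon\}$.
\end{theorem}

We first release the sums. A \emph{tilted gas} is a probability measure $\mu$ on the free coordinates of increasing tuples, the frozen ones being fixed, with density proportional to $(\Delta(y)e^{\sum\kappa_iy_i})^\beta$. Here $\kappa_i$ is arbitrary but constant on each run.

The logarithm of this density is strictly concave and tends to $-\infty$ at the boundary. Its maximizer $\gamma$ satisfies
\begin{equation}\label{equil}
\sum_{j\ne i}\frac1{\gamma_i-\gamma_j}+\kappa_i=0\qquad(i\text{ free}).
\end{equation}
Consequently the density is proportional to $e^{-\beta\mathcal H}$, where
\[
\mathcal H(y)=\sum_{i<j}\varphi\Bigl(\frac{y_j-y_i}{\gamma_j-\gamma_i}\Bigr),\qquad \varphi(u)=u-1-\log u\ge0 .
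\]
All limits below are taken along arbitrary sequences of tilted gases. They are therefore uniform.

\subsection{The ground state}
Put $g_i=\gamma_{i+1}-\gamma_i$, and call this gap \emph{internal} if $i$ and $i+1$ are free. The argument for part (c) below goes back to Stieltjes; see \cite{GK} for related statements about infinite equilibria.

\begin{lemma}\label{clock}
{\rm(a)} If $g_i$ is internal, then $g_{i\pm1}\ge g_i/3$, and $\sum_{j\ne l}g_i^2(\gamma_j-\gamma_l)^{-2}\le C$ for $l=i,i+1$.

{\rm(b)} The shorter of the two gaps bounding a run is at most $n$ times any internal gap of that run.

{\rm(c)} If $\operatorname{dist}(i,\Phi)\to\infty$, then $(\gamma_{i+j}-\gamma_i)/g_i\to j$ for each fixed $j$. Moreover, for each fixed $R$,
\[
\limsup\sum_{|j-i|>R}g_i^2(\gamma_j-\gamma_i)^{-2}\le C/R .
\]
\end{lemma}

\begin{proof}
Subtracting the equations \eqref{equil} for $i$ and $i+1$ gives
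\begin{equation}\label{two}
\sum_{j\ne i,i+1}\frac{g_i^2}{(\gamma_i-\gamma_j)(\gamma_{i+1}-\gamma_j)}=2 .
\end{equation}
All terms are positive, and (a) follows.

For (b), let $g_i$ be the smallest internal gap of the run and $g$ the shorter bounding gap. The terms of \eqref{two} from the run total at most $2\sum_{p<n}\frac1{p(p+1)}=2-2/n$. The other terms total at most $ng_i^2/g^2$. Hence $g\le ng_i$.

For (c), relabel and rescale so that $i=0$, $\gamma_0=0$ and $\gamma_1=1$. Put
\[
E_n(z)=z\prod_{j\ne0}(1-z/\gamma_j)e^{z/\gamma_j}.
\]
By \eqref{equil}, $E_n$ is a constant multiple of $e^{\kappa_0z}P_\gamma(z)$, and $E_n''(\gamma_j)=0$ for all $j$ in the run. By (a), $\sum\gamma_j^{-2}\le C$, and so $|E_n(z)|\le|z|e^{C|z|^2}$.

Pass to a subsequence along which $E_n\to E$ and each $\gamma_j$ converges. By (a), the limits of the $\gamma_j$ are distinct and tend to $\pm\infty$ with $j$. They are the zeros of $E$, they are simple, and $E''$ vanishes at each of them. Thus $q=-E''/E$ is entire.

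The function $s=E'/E$ satisfies $|s(z)|\le C(1+|z|)^2/|\operatorname{Im}z|$. Hence $|q|=|s'+s^2|\le C(1+|z|)^4/|\operatorname{Im}z|^2$. The maximum principle for $(z^2-T^2)^2q(z)$ on $|z|\le T$ shows that $q$ is a polynomial of degree at most two.

Since $E''+qE=0$ and $E$ has zeros tending to both $\pm\infty$, the polynomial $q$ is not eventually negative at either end. If it were a quadratic with positive leading coefficient, Sturm's theorem would give at least $cT^2$ zeros in $[T,2T]$ for large $T$. This contradicts $\sum\gamma_j^{-2}<\infty$. So $q$ is constant and the zeros are the integers.

Finally, the terms of \eqref{two} with $|j|\le R$ have a sum tending to $2-O(1/R)$. This bounds the tail.
\end{proof}

\subsection{Concentration}
Let $y,y'$ have gaps $h_i,h_i'$, and suppose that $|A_f(y)-A_f(y')|\ge\varepsilon$. Then $\sum\min(1,|\log(h_i/h_i')|)\ge cn$. Applying the inequality of arithmetic and geometric means to each factor of $\Delta$, we get
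\begin{equation}\label{mid}
\frac{\Delta((y+y')/2)}{\sqrt{\Delta(y)\Delta(y')}}\ge\prod_i\cosh\Bigl(\frac12\log\frac{h_i}{h_i'}\Bigr)\ge e^{cn}.
\end{equation}
As in \cite{Ma}, the Pr\'ekopa--Leindler inequality now gives $\mu(S)\mu(S')\le e^{-cn}$ whenever the values of $A_f$ on $S$ and $S'$ are $\varepsilon$ apart. Hence every tilted gas satisfies
\begin{equation}\label{conc}
\mu\bigl(|A_f-\operatorname{median}A_f|\ge\varepsilon\bigr)\le4e^{-cn}.
\end{equation}
We shall also use the fact \cite{BM} that a log-concave probability density $p$ on $\mathbb R^N$ satisfies
\begin{equation}\label{lc}
\int p\log\frac{\max p}{p}\le N .
\end{equation}

\subsection{The free energy}

\begin{proposition}\label{median}
For tilted gases, the median of $A_f$ tends to $a_\beta(f)$.
\end{proposition}

\begin{proof}
As coordinates we use $u_i=(y_{i+1}-y_i)/g_i$, for the internal gaps and for the shorter bounding gap of each run. Let $\mathcal Z_n=\int e^{-\beta\mathcal H}du$, and let $\Ent$ denote differential entropy in these coordinates.

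For a stationary law $\Q$ on $(0,\infty)^{\mathbb Z}$, put $S_r=u_1+\dots+u_r$ and $e_r=\E_\Q\varphi(S_r/r)$. Define
\[
\mathcal F(\Q)=\beta\sum_{r\ge1}e_r-h(\Q),\qquad h(\Q)=\inf_B\frac1B\Ent(u_1,\dots,u_B),
\]
with $\mathcal F=\infty$ if the series diverges. The infimum $\mathcal F_*$ of $\mathcal F$ is finite. Indeed $h\le\beta e_1+C$, while the integers with small independent uniform displacements give a finite value.

\emph{Step 1: a lower bound.} By \eqref{lc}, $\beta\E_\mu\mathcal H\le n$. So the sequence $(u_{i+j})_j$, seen from a uniformly random index $i$, is tight. Let $\Q$ be a subsequential limit; it is stationary. Lemma \ref{clock}(c) and Fatou's lemma give $\liminf\E_\mu\mathcal H/n\ge\sum e_r$.

We also have $\limsup\Ent(\mu)/n\le h(\Q)$. To see this, pass to relative entropy with respect to $\prod(1+u_i)^{-2}du_i$. It is superadditive, convex and lower semicontinuous, and the variables $\log(1+u_i)$ are uniformly integrable on average over $i$. Since $-\log\mathcal Z_n=\beta\E_\mu\mathcal H-\Ent(\mu)$, we obtain along the subsequence
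\begin{equation}\label{flow}
\liminf\bigl(-n^{-1}\log\mathcal Z_n\bigr)\ge\mathcal F(\Q).
\end{equation}

\emph{Step 2: trial measures.} Let $\mathcal F(\Q)<\infty$, and let $\Q(f)$ be the expectation of a summand of \eqref{Af} with gaps $u_i$. For any sequence of tilted gases and any small $\theta>0$, we construct laws $\nu$ such that, for large $n$,
\begin{equation}\label{trial}
\beta\E_\nu\mathcal H-\Ent(\nu)\le(\mathcal F(\Q)+C_\Q\theta)n,\qquad |\E_\nu A_f-\Q(f)|\le\theta .
\end{equation}
Since $\sum e_r<\infty$, we can let $B\to\infty$ along a sequence with $Be_B\to0$. The limits are taken in the order $n\to\infty$, then $B\to\infty$.

Cover all but $o(n)$ indices by consecutive disjoint groups of $B+1$ indices, at distance at least $L$ from $\Phi$. For free $i$, let $\tilde g_i$ be the gap to its left if that is internal, and otherwise the gap to its right. Place the end particles of the groups, and all free particles outside the groups, independently and uniformly within $\tilde g_i/B$ of $\gamma_i$.

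In each group, independently, sample $(u_1,\dots,u_B)$ from $\Q$ conditioned on $|S_B/B-1|\le\theta$. This event has probability tending to $1$. Take the gaps of the group proportional to the sample. The second part of \eqref{trial} is then clear.

We estimate the entropy. The conditioning lowers $\Ent(u_1,\dots,u_B)$ by at most $o(B)$, as one sees with the reference measure of Step 1. Pass to the variables $S_B$ and $\tilde u_j=Bu_j/S_B$, $j<B$. The Jacobian is $(S_B/B)^{B-1}$, and $\Ent(S_B)\le\log B$. Hence
\[
\Ent(\tilde u)\ge B(h(\Q)-\theta-o(1)).
\]
Each uniformly placed particle costs at most $\log B$. By Lemma \ref{clock}(b), the use of the $\tilde g_i$ in place of the coordinate gaps costs at most $L$ per run. With Lemma \ref{clock}(c) we obtain $\Ent(\nu)\ge n(h(\Q)-\theta-o(1))$.

We turn to the energy. Let $d_i=y_i-\gamma_i$, so that $|d_i|\le2B\tilde g_i$ for free $i$. If $i,j$ are not in the same group, then $(y_j-y_i)/(\gamma_j-\gamma_i)\ge c/B$. The corresponding term of $\mathcal H$ is therefore at most $C_B(d_i^2+d_j^2)(\gamma_i-\gamma_j)^{-2}$. By Lemma \ref{clock}(a) and (c), the pairs with $|i-j|>R$ or with an index outside the groups contribute at most $C_Bn/R+o(n)$. In the remaining terms the arguments of $\varphi$ agree, up to factors $1+o(1)$, with those for $\gamma_i=i$. Letting $R\to\infty$, we see that it suffices to bound the energy per group when $\gamma_i=i$.

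In that case the gaps of a group are $vu_j$, where $|v-1|\le2\theta$ and $\E(v-1)^2=o(1/B)$. We have
\[
\varphi(uv)=\varphi(u)+\varphi(v)+(u-1)(v-1)\le(1+C\theta)\varphi(u)+C_\theta(v-1)^2 .
\]
So the pairs within one group contribute at most $(1+C\theta)B\sum e_r+o(B)$. A single such pair at distance $a$ contributes at most $e_a'=Ce_a+o(1/B)$.

Take two particles in adjacent groups, at distances $a$ and $a'$ from the facing ends. By convexity of $\varphi$, they contribute at most $(ae'_a+a'e'_{a'}+CB^{-2})/(a+a'+1)$. The sum over such pairs is at most
\[
C\sum_{a\le B}ae_a'\log(2B/a)+O(1)=o(B),
\]
by dominated convergence.

For non-adjacent groups the argument of $\varphi$ is at least $1/4$, so the term is at most $C(d_i^2+d_j^2)/(i-j)^2$. Since $\varphi(u)\ge c(u-1)^2/(1+u)$, the particle at distance $a$ from the left end of its group satisfies $\E d_i^2\le CaBe_a'+C$. These pairs contribute at most $C\sum_{a\le B}ae_a'+O(1)=o(B)$ per group. This proves \eqref{trial}.

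\emph{Step 3: a common limit.} The relative entropy of $\nu$ with respect to $\mu$ is
\[
\beta\E_\nu\mathcal H-\Ent(\nu)+\log\mathcal Z_n\ge0 .
\]
By \eqref{flow} and \eqref{trial}, $-n^{-1}\log\mathcal Z_n\to\mathcal F_*$ for every sequence of tilted gases, and $\mathcal F$ has a minimizer $\Q_*$. The trial measures built from $\Q_*$ have relative entropy at most $C\theta n$. By the entropy inequality, they give mass at most $C\theta/c+o(1)$ to the exceptional set in \eqref{conc}. Letting $\theta\to0$ and then $\varepsilon\to0$, we conclude that the median tends to $\Q_*(f)$.

\emph{Step 4: identification.} Put $y_1=0$, and give $y_2<\dots<y_n$ the density proportional to $\Delta(y)^\beta e^{-\beta\sum y_i/2}$. This is a classical $\beta$-Laguerre ensemble. Conditionally on $y_n$ it is a tilted gas, so $\E A_f\to\Q_*(f)$.

Let $\varrho$ be the Marchenko--Pastur density on $(0,4)$. By \cite[Theorem 2]{JV}, for each $E\in(0,4)$ the points $\varrho(E)(y_i-nE)$ converge in law to $\mathrm{Sine}_\beta$ with unit intensity. For $f\ge0$, sum the terms of \eqref{Af} over the points falling in $[0,1]$, and integrate against $\varrho(E)\,dE$. Fatou's lemma gives $\liminf\E A_f\ge a_\beta(f)$. Applying this to $\|f\|_\infty\pm f$ yields $\Q_*(f)=a_\beta(f)$.
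\end{proof}

\begin{proof}[Proof of Theorem \ref{gas}]
Fix the frozen coordinates, and let $\sigma_0$ be the prescribed vector of sums. The integral of $\Delta^\beta$ over the fibre with sums $\sigma$ is log-concave in $\sigma$, and $\sigma_0$ is interior to its support. So we can choose $\kappa$ such that, in the tilted gas, the density $p$ of the sums is maximal at $\sigma_0$.

By \eqref{lc}, \eqref{conc} and Proposition \ref{median}, there is $\sigma_1$ with $p(\sigma_1)\ge e^{-4|\Phi|}p(\sigma_0)$ such that $|A_f-a_\beta(f)|\le\varepsilon/2$ on at least half of the mass of its fibre. Let $\pi_0$ be the probability to be bounded. Apply the Pr\'ekopa--Leindler inequality and \eqref{mid} to the bad part of the first fibre and the good part of the second. This gives
\[
p(\sigma_0)\ge p\Bigl(\frac{\sigma_0+\sigma_1}2\Bigr)\ge e^{cn}\sqrt{\pi_0\,p(\sigma_0)\,p(\sigma_1)/2}.
\]
Since $|\Phi|=o(n)$, the theorem follows.
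\end{proof}

\section{Proof of the main results}\label{s5}

In addition to $\tau=n^{-3}$ and $b=n^{-1/4}$, we fix
\[
K=\lceil L^3\rceil,\qquad \zeta=e^{-L^7},\qquad H=L^{11}.
\]
In the first two subsections, $P\in\A$ is regular and has roots $x$.

\subsection{Counting in small balls}

\begin{proposition}\label{ball}
There is an integer form $M$ of degree $k$, $1\le k\le CH$, with the following properties.

{\rm(a)} Every $\|\cdot\|_x$-ball of radius $\tau(1+O(n^{-2}))$ contains at most $e^{o(n)}\Delta(x)\vv(x)$ points of $\Lambda_n$.

{\rm(b)} Let $y$ be a configuration with $P_y-P\in M\mathcal P_{n-k}$, such that $\|\cdot\|_x$ and $\|\cdot\|_y$ agree up to a factor $e^{H/2}$. Then at least $e^{-o(n)}\Delta(y)\vv(y)$ polynomials $Q\in\A$ satisfy $\|Q-P_y\|_y\le\tau$.
\end{proposition}

\begin{proof}
The norm dual to $\|\cdot\|_x$ is $(\sum\delta_i^2\xi_i^2)^{1/2}$, where $\xi_i=\ell(P/(X-x_i))$. Proposition \ref{key} with $\rho_i=\delta_i$, together with \eqref{reg}, shows that it satisfies \eqref{rank}.

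Select integer functionals successively, each at positive distance less than $e^H$ from the span of the preceding ones, until this is no longer possible. Subtracting integer combinations of the preceding ones, we may assume that each has norm at most $ne^H$. Let $r$ be their number and $\mathcal V$ their span. Corollary \ref{common} gives a common annihilator $M$ of degree $k$, with $r\le k\le CH$.

Let $\Gamma\subset\Lambda_n$ be the lattice on which $\mathcal V$ vanishes. It contains $M\Lambda_{n-k}$. Its dual is the projection of the lattice of integer functionals along $\mathcal V$, and this has no nonzero vector shorter than $e^H$. By \eqref{cov}, the covering radius of $\Gamma$ in its span is at most $n^2e^{-H}$.

In any Euclidean norm, $\covol\Gamma=\covol\Lambda_n\cdot\covol\Gamma^\perp$, where $\Gamma^\perp$ is the lattice of integer functionals in $\mathcal V$. The inequalities of Hadamard and Minkowski, with \eqref{rank}, give $\covol\Gamma^\perp=e^{O(H^2)}$. This holds for the norm at $x$, and hence for the norm at $y$.

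For (a), note that a coset of $\Gamma$ is determined by the values of the $r$ selected functionals. So the ball meets at most $e^{O(H^2)}$ cosets. Apply \eqref{vor} to each of them, and use $\omega_{n-r}\tau^{n-r}=e^{o(n)}\omega_n\tau^n$.

For (b), the coefficients of $X^{n-1},\dots,X^{n-m}$ are integer functionals of norm at most $n^C$. They therefore lie in $\mathcal V$. So all elements of $P+\Gamma$ have the same value of $\sum V(x_i)$. Lemma \ref{pert} ensures that their roots are positive when they lie in the ball. It remains to ensure irreducibility.

The form $M$ is $D_\ell$ for a functional with $|\ell(X^j)|\le e^{n^C}$. By Cramer's rule, its coefficients obey a bound of the same kind. Hence some prime $p\le n^C$ divides neither the leading coefficient of the polynomial $M$ nor the nonzero integer $\operatorname{Res}(M,P)$.

Modulo $p$, the set $P+M\Lambda_{n-k}$ consists of all monic polynomials of degree $n$ with a prescribed invertible residue modulo $M$ and with $k-\deg M$ prescribed coefficients after the leading one. By the prime polynomial theorem for such classes, with Weil's error term \cite{Ha,Rh}, the number of irreducible ones is
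\[
\frac{p^{\,n-k+\deg M}}{n\,\#(\mathbb F_p[X]/M)^\times}+O(p^{n/2})\ge\frac{p^{n-k}}{2n}.
\]
So at least $p^{n-k}/(2n)$ cosets of $p\Gamma$ in $P+\Gamma$ consist of irreducible polynomials.

The center $P_y$ lies in the affine span of $P+\Gamma$. In the norm at $y$, the covering radius of $p\Gamma$ is at most $pn^2e^{-H/2}\le\tau/n$. Apply \eqref{vor} to each of these cosets.
\end{proof}

\subsection{Resampling within a residue class}
Let $\mathcal G=\{A/M:A\in\mathcal P_k\}$. Suppose that some roots $x_i$ are moved to points $\tilde y_i$ along real segments free of zeros of $M$. Then
\begin{equation}\label{abel}
\sum_i\int_{x_i}^{\tilde y_i}g=0\ \text{ for all }g\in\mathcal G
\quad\Longrightarrow\quad P_{\tilde y}-P\in M\mathcal P_{n-k}.
\end{equation}
Indeed, if $\theta$ is a zero of $M$ of order $e$, the complexification of $\mathcal G$ contains $(X-\theta)^{-j}$ for $1\le j\le e$. So $P_{\tilde y}/P-1$ vanishes to order $e$ at $\theta$. The space $\mathcal G$ also contains $X^j$ for $j<k-\deg M$. So the first $k-\deg M$ power sums are unchanged. This proves \eqref{abel}.

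\emph{Two sets of correcting roots.} Call a root $x_i$ \emph{admissible} if $x_i\le L^2$, $\delta_i\ge\zeta$, and $x_i$ is at distance at least $10kb$ from $0$ and from the complex zeros of $M$. By regularity, all but $o(n)$ roots are admissible. A maximal $b$-separated set $\mathcal X_0$ of admissible roots therefore has at least $cn^{1/20}$ elements.

For a $k$-element set $W\subset\mathcal X_0$, put $\mathsf D(W)=\Delta(W)/\prod_{w\in W}|M(w)|$. Any two values of $\mathsf D$ have ratio at most $n^{Ck^2}$. Let $W_j$ maximize $\mathsf D$ in $\mathcal X_j$, and put $\mathcal X_{j+1}=\mathcal X_j\setminus W_j$. For some $j\le Ck^2L$ we must have $\mathsf D(W_{j+1})\ge\mathsf D(W_j)/2$. Fix such a $j$, and set
\[
W=W_j,\qquad W'=W_{j+1},\qquad \|g\|=\max_{\mathcal X_j}|g| .
\]

The Lagrange basis of $\mathcal G$ for the points $w_a$ of $W$ is
\[
g_a=\frac{M(w_a)}{M(X)}\prod_{a'\ne a}\frac{X-w_{a'}}{w_a-w_{a'}} .
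\]
The values of $|g_a|$ on $\mathcal X_j$ are ratios of values of $\mathsf D$, or zero. Hence $\|g_a\|\le2$, and the same holds for the Lagrange basis for $W'$.

Suppose that $w\in\mathcal X_j$ is at distance at least $T$ from one of the sets $W,W'$, where $b\le T\le5kb$. Expand $g$ in the Lagrange basis for that set. The product formula shows that
\begin{equation}\label{bern}
|g(z)|\le Ck\|g\|\qquad(g\in\mathcal G,\ z\in\mathbb C,\ |z-w|\le T/k).
\end{equation}
This applies with $T=b$ to every point of $W\cup W'$, because the two sets are disjoint. So $|g'|\le Ck^2b^{-1}\|g\|$ within $b/(2k)$ of these points.

\begin{lemma}\label{solve}
Let $\psi$ be a linear functional on $\mathcal G$ with $\|\psi\|\le n^{-2/3}$. There are $s_a$ with $|s_a|\le4\|\psi\|$ such that $\sum_a\int_{w_a}^{w_a+s_a}g=\psi(g)$ for all $g\in\mathcal G$. The same holds for $W'$.
\end{lemma}

\begin{proof}
In the Lagrange basis the equations read $s_a=\psi(g_a)+O(k^3b^{-1}|s|_\infty^2)$. The right side maps the cube $|s|_\infty\le4\|\psi\|$ continuously into itself. Apply Brouwer's theorem.
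\end{proof}

\emph{The free roots.} By \eqref{reg}, there is a residue class of indices modulo $K$, whose elements we call \emph{pins}, such that
\begin{equation}\label{pins}
\sum_{\text{pins}}\log(1/\delta_i)\le Cn/L .
\end{equation}
A \emph{block} consists of the roots from one pin to the next, inclusive. It is \emph{good} if its roots are admissible, its length is at most $L^7/n$, and its distance from $W_0\cup\dots\cup W_{j+1}$ is at least $20kb$. The interior indices of good blocks are free. All other indices form the set $\Phi=\Phi(P)$.

We have $|\Phi|\le Cn/L^2$. Indeed, at most $Cn/L^2$ roots exceed $L^2$. At most $Cn/L^5$ of the remaining blocks are too long or contain a root with $\delta_i<\zeta$. By regularity, the distance conditions affect at most $L^Cn^{19/20}$ roots.

Each good block lies within $2b$ of a point of $\mathcal X_j$ to which \eqref{bern} applies with $T=5kb$. Hence, on good blocks,
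\begin{equation}\label{ongood}
|g|\le Ck\|g\|,\qquad |g'|\le Ckb^{-1}\|g\| .
\end{equation}

Let $\mathcal C$ be the convex set of configurations $y$ that agree with $x$ on $\Phi$ and whose sum over each run is within $n^{-2}$ of that of $x$. Put $\mathcal C^\circ=(1-n^{-2})\mathcal C+n^{-2}x\subset\mathcal C$. Every gap of $y\in\mathcal C^\circ$ is at least $n^{-2}$ times the corresponding gap of $x$. The contraction decreases each difference by a factor no smaller than $1-n^{-2}$. So, integrating over the free coordinates,
\begin{equation}\label{shrink}
\int_{\mathcal C}\Delta^\beta\le C\int_{\mathcal C^\circ}\Delta^\beta .
\end{equation}

\begin{proposition}\label{move}
For each $y\in\mathcal C^\circ$, one can move the points of $W\cup W'$ by $O(n^{-2/3})$ so that the resulting configuration $\tilde y$ satisfies the hypotheses of Proposition \ref{ball}{\rm(b)}, and
\begin{equation}\label{loss}
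\Delta(\tilde y)\ge e^{-o(n)}\Delta(y),\qquad
\prod_i\delta_i(\tilde y)\ge e^{-o(n)}\prod_{i\in\Phi}\delta_i(x)\prod_{i\notin\Phi}\delta_i(y).
\end{equation}
\end{proposition}

\begin{proof}
Compare $g$ with a constant on each good block. By \eqref{ongood},
\[
\Bigl|\sum_i\int_{x_i}^{y_i}g\Bigr|\le Ck\|g\|\bigl(n\cdot n^{-2}+nb^{-1}(L^7/n)^2\bigr)\le n^{-2/3}\|g\| .
\]
Cancel this functional by moving $W$, using Lemma \ref{solve}. Move each of these $k$ points by a further amount at most $4n\zeta^2$, so that it is at distance at least $\zeta^2$ from all other points. This creates a functional of norm at most $n^2\zeta^2$. Cancel it by moving $W'$, by amounts much smaller than $\zeta$. By \eqref{abel}, $P_{\tilde y}-P\in M\mathcal P_{n-k}$.

In both $x$ and $\tilde y$, every moved point is at distance at least $\zeta^2$ from all other points and from $0$.

When a point of $W\cup W'$ is moved, each factor of $\Delta$ coming from a point at distance at least $b/2$ changes by a ratio $1+O(n^{-5/12})$. There are at most $n^{19/20}$ other factors, and each changes by a ratio at least $\zeta^2$. This proves the first inequality in \eqref{loss}. For the second, $\delta_i(y)\ge n^{-2}\delta_i(x)$ on $\Phi$. Passing from $y$ to $\tilde y$ changes only $O(k)$ of the $\delta_i$, each by a ratio at least $\zeta^2$.

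It remains to compare the norms. Label the points so that $x_i$ moves to $\tilde y_i$, and put
\[
\Pi=\max_i\prod_{l\ne i}\Bigl(1+\frac{|x_l-\tilde y_l|}{|\tilde y_i-\tilde y_l|}\Bigr).
\]
Let $\|G\|_x\le1$. If $x_i$ has not moved, then
\[
|G(\tilde y_i)|\le\delta_i(x)|P'(x_i)|\le\zeta^{-2}\Pi\,\delta_i(\tilde y)|P'_{\tilde y}(\tilde y_i)| .
\]
If it has moved, Lagrange interpolation gives
\[
|G(\tilde y_i)|\le\sum_{j}\prod_{l\ne j}|\tilde y_i-x_l|\le n\zeta^{-2}\Pi\,|P'_{\tilde y}(\tilde y_i)| .
\]
Thus $\|G\|_{\tilde y}\le n^2\zeta^{-4}\Pi$.

A particle in a good block of length $a$, at distance $s$ from $\tilde y_i$, contributes to $\Pi$ a factor at most
\[
1+\frac a{\max(s,\zeta^2)}\le\Bigl(\frac{s+a+\zeta^2}{s+\zeta^2}\Bigr)^2 .
\]
These bounds telescope over the blocks on either side of $\tilde y_i$. So the free particles contribute at most $(n/\zeta)^{CK}$. The points of $W\cup W'$ are $b$-separated. All but two of them therefore contribute $1+O(n^{-5/12})$ each, and those two contribute at most $\zeta^{-2}$ each. Hence $\Pi\le e^{CL^{10}}$, and $\|\cdot\|_{\tilde y}\le e^{H/2}\|\cdot\|_x$. The argument is symmetric in $x$ and $\tilde y$.
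\end{proof}

\subsection{Comparison of weights}

\begin{proof}[Proof of Theorem \ref{main}]
Bounded Lipschitz functions generate the weak topology, so we may assume that $f$ is Lipschitz. Call $P\in\A$ \emph{bad} if it is regular and $|A_f(x)-a_\beta(f)|>2\varepsilon$. By Theorem \ref{apriori}, it suffices to bound the weight of the bad polynomials.

Fix the choices of the preceding subsection for each bad $P$. The \emph{type} of $P$ consists of
\begin{itemize}
\item the set $\Phi$;
\item for each $i\in\Phi$, the dyadic interval with length in $(\tau\delta_i/2,\tau\delta_i]$ that contains $x_i$;
\item for each run, the integer part of $n^3$ times its sum.
\end{itemize}
For each type $\mathcal T$ choose a bad representative, with roots $x$ and associated sets $\mathcal C,\mathcal C^\circ$. Put
\[
J(\mathcal T)=\prod_{i\in\Phi}\delta_i(x)\int_{\mathcal C^\circ}\Delta^\beta .
\]
Factors $n^{O(|\Phi|)}$ are $e^{o(n)}$ and will be absorbed without comment.

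\emph{Step 1: the bad polynomials of type $\mathcal T$ have weight at most $e^{-cn+o(n)}J(\mathcal T)$.}
For such a polynomial, with roots $x'$, Lemma \ref{pert} gives
\[
\Delta(x')^{\beta-1}\le C\int_{|y-x'|_{x'}\le\tau}\frac{\Delta(y)^{\beta-1}}{\vv(y)}\,dy .
\]
Fix $y$, and consider the polynomials whose ellipsoids contain it. They lie within $\tau(1+O(n^{-2}))$ of $P_y$, in the norm of any one of them. By Proposition \ref{ball}(a), there are at most $e^{o(n)}\Delta(y)\vv(y)$ of them.

Each such $y$ satisfies $|A_f(y)-a_\beta(f)|>\varepsilon$. It also lies in the set $\mathcal C'$ of configurations with $|y_i-x_i|\le3\tau\delta_i(x)$ on $\Phi$ and with run sums within $n^{-2}/2$ of those of $x$. The set $\mathcal C'$ is a union of fibres. By Theorem \ref{gas}, the weight in question is at most $e^{-cn+o(n)}\int_{\mathcal C'}\Delta^\beta$.

For fixed frozen coordinates, apply the piecewise affine map that takes them to those of $x$. Its slopes are $1+O(\tau)$, and it changes each run sum by $O(K\tau)$. So it maps into $\mathcal C$, and it changes $\Delta$ and the volume element by bounded factors. Integrating over the frozen coordinates and using \eqref{shrink}, we obtain the claim.

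\emph{Step 2: a set $\mathcal N(\mathcal T)\subset\A$ of weight at least $e^{-o(n)}J(\mathcal T)$.}
For $y\in\mathcal C^\circ$, let $\mathcal N(y)$ be the set of $Q\in\A$ with $\|Q-P_{\tilde y}\|_{\tilde y}\le\tau$. Let $\mathcal N(\mathcal T)$ be the union of these sets. By Propositions \ref{ball}(b) and \ref{move},
\begin{equation}\label{pointwise}
\sum_{Q\in\mathcal N(y)}\Delta(Q)^{\beta-1}\ge e^{-o(n)}\omega_n\tau^n\Delta(y)^\beta\prod_{i\in\Phi}\delta_i(x)\prod_{i\notin\Phi}\delta_i(y).
\end{equation}

The points of $W\cup W'$ stay away from the good blocks. So the free particles have the same ranks, positions and values $\delta_i$ in $y$ and in $\tilde y$. Let $Q\in\mathcal N(y)$ have roots $q$. By Lemma \ref{pert}, $\delta_i(y)=(1+O(n^{-2}))\delta_i(q)$ for free $i$. Also, the free coordinates of $y$ lie in an ellipsoid determined by $Q$, of volume at most
\[
C\omega_{n-|\Phi|}\tau^{n-|\Phi|}\prod_{i\notin\Phi}\delta_i(q)=e^{o(n)}\omega_n\tau^n\prod_{i\notin\Phi}\delta_i(q).
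\]
Divide \eqref{pointwise} by $\prod_{i\notin\Phi}\delta_i(y)$. On the left, replace the condition $Q\in\mathcal N(y)$ by the weaker condition that $Q\in\mathcal N(\mathcal T)$ and $y$ lies in the ellipsoid of $Q$. Integration over $\mathcal C^\circ$ proves the claim.

\emph{Step 3: each $Q\in\A$ belongs to $\mathcal N(\mathcal T)$ for at most $e^{o(n)}$ types.}
There are $n^{O(|\Phi|)}$ choices for $\Phi$, the indices of $W\cup W'$, the rounded sums, and the lengths of the dyadic intervals. It remains to locate these intervals.

For $i\in\Phi$ with $x_i\notin W\cup W'$, the point $x_i$ belongs to $\tilde y$. So it is within $2\tau\delta_i(\tilde y)$ of a root of $Q$. If $i$ is not a pin, then $\delta_i(\tilde y)\le\delta_i(x)$, except possibly at the $O(k)$ neighbors of $W\cup W'$. This leaves $O(n)$ choices for the interval. At those neighbors $\delta_i(\tilde y)\le\delta_i(x)/\zeta$. For them, and for the points of $W\cup W'$, there are at most $n^C/\zeta$ choices each. For a pin there are at most $n^C/\delta_i(x)$ choices. By \eqref{pins}, the product of all these numbers is $e^{o(n)}$.

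Combining the three steps, the bad polynomials have weight at most
\[
e^{-cn+o(n)}\sum_{\mathcal T}J(\mathcal T)\le e^{-cn+o(n)}\sum_{\mathcal T}\sum_{Q\in\mathcal N(\mathcal T)}\Delta(Q)^{\beta-1}\le e^{-cn+o(n)}Z_{n,\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The quantity $Rh_i/(h_i+\dots+h_{i+R-1})$ is a continuous function of $R-1$ consecutive gap ratios. Under the Palm measure of $\mathrm{Sine}_1$ with unit intensity, the mean of $R$ consecutive gaps tends to $1$ in probability. So the law of this quantity tends to $G_1$ as $R\to\infty$. Since $G_1$ is continuous, finitely many bounded continuous test functions control the supremum over $s$ to within $\varepsilon$. Apply Theorem \ref{main} to them with $V(x)=x$ and $\beta=1$. Each $P\in\A$ corresponds to exactly $n$ algebraic integers.
\end{proof}

\end{document}
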